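\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problemA}{Problem A}
\newtheorem*{problemB}{Problem B}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\po}{\partial\Omega}
\newcommand{\D}{\nabla}
\numberwithin{equation}{section}

\title{Generic Growth of Vorticity for Three-Dimensional Flows of an Ideal Fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the vorticity of a three-dimensional incompressible Euler flow is unbounded for a dense $G_\delta$ set of initial velocities in the $C^{1,\alpha}$ closure of the smooth data. The fluid fills all of space, or a star-shaped container at whose wall the vorticity vanishes. For generic data in $H^s$, $s\ge3$, the $H^s$ norm is unbounded. Both results come with power rates. They establish, in these classes, the three-dimensional form of Yudovich's conjecture on loss of smoothness.
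\end{abstract}

\section{Introduction}

Yudovich (1974, 2000) found flows of an ideal incompressible fluid that gradually lose their smoothness. In the plane this means that the vorticity gradient is unbounded in time. In space it means that the vorticity itself is. He conjectured that such behavior is typical; see Morgulis et al.\ (2008) and the survey of Drivas and Elgindi (2023).

The planar problem is much the better understood. Koch (2002) linked instability of steady flows in $C^{1,\alpha}$ to growth of the deformation gradient. Drivas and Elgindi (2023) and Drivas et al.\ (2024) proved generic growth near certain stable steady states. Alazard and Said (2026) obtained loss of regularity for a dense $G_\delta$ set of smooth data. In three dimensions, unbounded vorticity has been proved for particular flows, both in infinite time (Choi and Jeong, 2021; Gustafson et al., 2023) and in finite time (Elgindi, 2021; Chen and Hou, 2022). We know of no earlier result for typical three-dimensional data.

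Here the fluid occupies $\Om=\R^3$ or a smooth bounded star-shaped region. Its velocity is $u$, its vorticity is $\omega=\curl u$, and $T\in(0,\infty]$ is the lifespan of the classical solution. After collecting the necessary tools in Section 2, we solve in Sections 3 and 4 the following.

\begin{problemA}
Show that $\sup_{0\le t<T}\|\omega(t)\|_\infty=\infty$ for a dense $G_\delta$ set of initial velocities in $X^\alpha$, $0<\alpha<1$.
\end{problemA}

The space $X^\alpha$ is the closure in $L^2\cap C^{1,\alpha}$ of the smooth data with compactly supported vorticity. Proposition \ref{pA} gives more: generically $(1+t)^{-\beta}\|\omega(t)\|_\infty$ is unbounded for every $\beta<\kappa$, where
\begin{equation}\label{kappa}
\kappa=3/5\ \text{ for bounded }\Om,\qquad \kappa=3/14\ \text{ for }\Om=\R^3.
\end{equation}
No symmetry is imposed, and the data need not be close to a steady state.

The method comes from nonlinear elastostatics. Rosakis (2025), following Knops and Stuart (1984), proves uniqueness of equilibria by means of Green's Identity, the balance law associated with dilations. It turns the energy into a boundary integral, which is then controlled by a sign condition on $x\cdot n$. Now the particle motion $y$ of an ideal fluid is a critical point of $\iint\frac12|y_t|^2$ subject to $\det\D y=1$, so it resembles an incompressible elastic equilibrium in space-time. Its Green's Identity (Lemma \ref{green}) has a term on the final time slice and a term on the wall. The wall term is nonnegative when $x\cdot n\ge0$. The final term must therefore grow at least linearly in time, for every nonzero flow with compactly supported vorticity.

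To convert this into vortex stretching we introduce a \emph{Connection Condition} on the initial vortex lines (Definition \ref{cc}). It says that a function is controlled by its derivative along those lines. Under this condition the vorticity bounds the final term, so it grows too (Proposition \ref{pgrow}). In Section 4 we show that the condition holds for a dense set of data.

In Section 5 we turn to smoother classes. Let $Y^s$ be the closure in $H^s$ of the same smooth data. For $\Om=\R^3$ it contains every divergence-free field in $H^s$.

\begin{problemB}
Given an integer $s\ge3$, show that $\sup_{0\le t<T}\|u(t)\|_{H^s}=\infty$ for a dense $G_\delta$ set of initial velocities in $Y^s$.
\end{problemB}

This is solved, again with a rate, in Proposition \ref{pB}. Section 6 gives some consequences, examples that show the role of the hypotheses, and the cases that remain open.

Several ingredients are borrowed. The impulse variable $m$ is due to Kuz'min (1983) and Oseledets (1989). Green's Identity is an elementary consequence of its transport law, and we claim no priority for the formula itself. In $\R^3$ we dilate in a transverse direction, as de Bouard and Saut (1997) and Lokharu and Nilsson (2026) do for solitary waves. The Baire argument follows the planar works above. The branching field of Lemma \ref{comb} is in the spirit of the multiscale constructions of Alberti et al.\ (2019) and Kumar (2024). The wave packets of Section 5 are those of Friedlander and Vishik (1991) and Lifschitz and Hameiri (1991); see also Vasseur and Vishik (2020).

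\section{Preliminaries}

Throughout, $\Om$ is either $\R^3$ or a bounded open set with $C^\infty$ boundary that is star-shaped about the origin. In the second case the outward unit normal satisfies $x\cdot n\ge0$ on $\po$. In both cases $\Om$ is diffeomorphic to $\R^3$. The Euler equations are
\begin{equation}\label{euler}
u_t+(u\cdot\D)u+\D p=0,\quad \diver u=0\ \text{ in }\Om,\qquad u\cdot n=0\ \text{ on }\po.
\end{equation}
Let $P$ be the orthogonal projection of $L^2$ onto the divergence-free fields tangent to $\po$. By the Schauder estimates, $P$ maps $C^{1,\alpha}$ fields supported in a fixed compact subset of $\Om$ continuously into $L^2\cap C^{1,\alpha}$. We write $\|\cdot\|_q$ for the $L^q$ norm and set $\|u\|_{H^s}^2=\sum_{j\le s}\|\D^ju\|_2^2$.

\begin{definition}
(i) $\mathcal S=\{Pm_0: m_0\in C_c^\infty(\Om,\R^3)\}$.

(ii) $X^\alpha$ and $Y^s$ are the closures of $\mathcal S$ in $L^2\cap C^{1,\alpha}$ and in $H^s$, respectively.

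(iii) A flow is localized if $u(0)=Pm_0\ne0$ for some $m_0\in C^{1,\alpha}$ supported in a compact set $K\subset\Om$.
\end{definition}

Every nonzero datum with compactly supported vorticity gives a localized flow. Indeed, it is a gradient outside a large embedded ball, and one obtains $m_0$ by subtracting the gradient of a cut-off potential.

We use the following classical facts. For $\R^3$ see Beale et al.\ (1984) and Bahouri et al.\ (2011, Chapter 7). For bounded regions see Bourguignon and Brezis (1974), Ferrari (1993), Koch (2002) and Dutrifoy (2003).

\begin{lemma}\label{std}
Let $u_0\in L^2\cap C^{1,\alpha}$ be divergence free and tangent to $\po$.

(i) There is a unique maximal solution of \eqref{euler} on an interval $[0,T)$ with $u(0)=u_0$. It is bounded in $L^2\cap C^{1,\alpha}$ on compact time intervals, $u$, $\D u$ and $\D p$ are continuous, and the energy $E=\frac12\|u\|_2^2$ is constant.

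(ii) If $T<\infty$, then $\|\omega(t)\|_\infty$ is unbounded on $[0,T)$.

(iii) If $u_0\in H^s$ with $s\ge3$ an integer, then $u$ is bounded in $H^s$ on compact subintervals of $[0,T)$.

(iv) Let $\tilde u$ be as regular as in (i) and solve \eqref{euler} with a body force $g$. With $L=\sup_{[0,t]}\|\D\tilde u\|_\infty$,
$$\|u(t)-\tilde u(t)\|_2\le e^{Lt}\Bigl(\|u(0)-\tilde u(0)\|_2+\int_0^t\|g\|_2\,dt'\Bigr).$$
\end{lemma}

The particle motion is defined by $y_t(t,a)=u(t,y(t,a))$, $y(0,a)=a$. Each $y(t,\cdot)$ is a volume-preserving $C^1$ diffeomorphism of $\bar\Om$, with inverse $A(t,\cdot)$. For a localized flow put $\omega_0=\curl m_0$, $D_t=y(t,K)$, and define the \emph{impulse density} by
\begin{equation}\label{m}
m(t,y(t,a))=\D y(t,a)^{-T}m_0(a).
\end{equation}
It is continuous and vanishes outside $D_t$.

\begin{lemma}\label{weber}
For a localized flow there is $\varphi(t,\cdot)\in C^1(\bar\Om)$ such that, with $\Phi=\varphi\circ A$,
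\begin{gather}
u=m+\D\Phi,\label{dec}\\
(\D y)\omega_0=\omega\circ y,\qquad \omega_0\cdot\D\varphi=(\omega\cdot u)\circ y-\omega_0\cdot m_0.\label{cauchy}
\end{gather}
If $\Om=\R^3$, then for each $t$, as $|x|\to\infty$, we have $\Phi=\mathrm{const.}+O(|x|^{-2})$, $u=O(|x|^{-3})$ and $\D u=O(|x|^{-4})$.
\end{lemma}

\begin{proof}
Write $u_0=m_0+\D\varphi_0$. Since $y_{tt}=-(\D p)\circ y$,
$$\partial_t(\D y^Ty_t)=\D\bigl(\tfrac12|y_t|^2-p\circ y\bigr).$$
Integration in time gives Weber's formula
$$\D y^T(u\circ y)=m_0+\D\varphi,\qquad \varphi=\varphi_0+\int_0^t(\tfrac12|u|^2-p)\circ y\,dt',$$
which is \eqref{dec}. Its distributional curl is Cauchy's formula, the first of \eqref{cauchy}. Its scalar product with $\omega_0$ gives the second. In $\R^3$ we have $\D\Phi\in L^2$ and $\Delta\Phi=-\diver m$. So, up to a constant, $\Phi$ is the Newtonian potential of the divergence of a compactly supported field, and the decay follows.
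\end{proof}

\begin{lemma}[Green's Identity]\label{green}
Consider a localized flow. If $\Om$ is bounded, then
\begin{equation}\label{g1}
\frac{d}{dt}\int_\Om x\cdot m\,dx=5E+\frac12\int_{\po}(x\cdot n)|u|^2\,dS.
\end{equation}
If $\Om=\R^3$ and $\xi(x)=Mx+c$ is any affine field, then
\begin{equation}\label{g2}
\frac{d}{dt}\int_{\R^3}\xi\cdot m\,dx=E\tr M+\int_{\R^3}u\cdot Mu\,dx.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{m}, $\int\xi\cdot m\,dx=\int_Km_0\cdot(\D y)^{-1}\xi(y)\,da$. Differentiate, using $\partial_t(\D y)^{-1}=-(\D y)^{-1}(\D u)\circ y$, to find
\begin{equation}\label{comm}
\frac{d}{dt}\int_\Om\xi\cdot m\,dx=\int_\Om m\cdot w\,dx=\int_\Om u\cdot w\,dx-\int_\Om\D\Phi\cdot w\,dx,
\end{equation}
where $w=Mu-(\xi\cdot\D)u$ is continuous and divergence free in the sense of distributions. In $\R^3$ the last integral vanishes by the decay in Lemma \ref{weber}, and $-\int u\cdot(\xi\cdot\D)u=E\tr M$. This proves \eqref{g2}.

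For bounded $\Om$ take $\xi=x$. Then
$$\int_\Om u\cdot w\,dx=5E-\frac12\int_{\po}(x\cdot n)|u|^2\,dS.$$
Also $w=3u-\curl(u\times x)$ and $\int_\Om u\cdot\D\Phi=0$. On $\po$ we have $m=0$, hence $\D\Phi=u$, while $n\times(u\times x)=(x\cdot n)u$. Therefore
$$-\int_\Om\D\Phi\cdot w\,dx=\int_{\po}\bigl(n\times(u\times x)\bigr)\cdot\D\Phi\,dS=\int_{\po}(x\cdot n)|u|^2\,dS,$$
and \eqref{g1} follows from \eqref{comm}.
\end{proof}

In $\R^3$, the choice $M=0$ shows that the total impulse $I=\int m\,dx$ is constant. A vortex can make $\int x\cdot m$ grow merely by travelling along $I$. To remove this effect we fix a unit vector $e$ with $e\cdot I=0$, and define
\begin{equation}\label{J}
J(t)=\begin{cases}\displaystyle\int_\Om x\cdot m\,dx&\text{if $\Om$ is bounded},\\[2mm]
\displaystyle\int_{\R^3}\bigl((x-z)\cdot e\bigr)(m\cdot e)\,dx&\text{if }\Om=\R^3.\end{cases}
\end{equation}
The second expression does not depend on $z\in\R^3$. From \eqref{g1} with $x\cdot n\ge0$, or from \eqref{g2} with $M=e\otimes e$, we obtain
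\begin{equation}\label{mono}
J(t)\ge J(0)+Et\qquad\forall t\in[0,T).
\end{equation}

\section{The Vorticity Growth Problem}

By \eqref{cauchy}, the vorticity controls the derivatives of $y$ and $\varphi$ along the initial vortex lines. We single out the data for which this is enough to control $y$ and $\varphi$ themselves.

\begin{definition}\label{cc}
Let $m_0\in C^{1,\alpha}$ be supported in a compact set $K\subset\Om$ with nonempty interior, and let $\omega_0=\curl m_0$. We say that $m_0$ satisfies the Connection Condition if there are $a_*\in\partial K$ and $\Gamma>0$ such that
\begin{equation}\label{CC}
\sup_{\partial K}|f-f(a_*)|+\int_K|f-f(a_*)|\,da\le\Gamma\sup_K|\omega_0\cdot\D f|\qquad\forall f\in C^1(\Om).
\end{equation}
\end{definition}

The condition forces $\omega_0\not\equiv0$, so the flow with datum $Pm_0$ is localized.

\begin{proposition}\label{pgrow}
Suppose that $m_0$ satisfies the Connection Condition and $u(0)=Pm_0$. Then there is $c>0$ such that, with $\kappa$ as in \eqref{kappa},
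$$1+\|\omega(t)\|_\infty\ge c\,t^\kappa\qquad\forall t\in[0,T).$$
\end{proposition}

\begin{proof}
Fix $t$ and put $N=1+\|\omega(t)\|_\infty$. The constants $C$ below do not depend on $t$.

{\bf Step 1.} We estimate $\Phi$ on $D_t$, and the size of $D_t$. The vorticity is supported in $D_t$, whose volume is $|K|$. The $L^{12}$ estimate for the div--curl system therefore gives $\|u\|_{W^{1,12}}\le C(\|u\|_2+\|\omega\|_{12})\le CN$. By the Gagliardo--Nirenberg inequality,
$$\|u\|_\infty\le C\|u\|_2^{1/3}\|u\|_{W^{1,12}}^{2/3}\le CN^{2/3}.$$
Hence $|\omega_0\cdot\D\varphi|\le CN^{5/3}$ by \eqref{cauchy}. Put $\Psi=\Phi-\varphi(t,a_*)$. Applying \eqref{CC} to $\varphi$, and recalling that $y$ preserves volume, we get
\begin{equation}\label{in}
\sup_{\partial D_t}|\Psi|+\int_{D_t}|\Psi|\,dx\le CN^{5/3}.
\end{equation}
Next apply \eqref{CC} to the components of $y$. The first of \eqref{cauchy} gives
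\begin{equation}\label{diam}
\diam D_t=\diam\partial D_t\le CN.
\end{equation}

{\bf Step 2.} We show that
\begin{equation}\label{out}
|\Psi|\le CN^{5/3}\quad\text{on }\bar\Om\setminus D_t.
\end{equation}
Let $g=(\Psi-\max_{\partial D_t}\Psi)_+$ outside $D_t$ and $g=0$ on $D_t$. This function is bounded and Lipschitz. Since $u$ is divergence free, and is either tangent to $\po$ or $O(|x|^{-3})$, we have $\int u\cdot\D g=0$. Outside $D_t$ we have $u=\D\Psi$, so $\int|\D g|^2=0$ and $g=0$. The same argument applies to $-\Psi$, and \eqref{out} follows from \eqref{in}.

{\bf Step 3.} We bound $J(t)$, using $m=u-\D\Psi$.

{\bf Case 1.} If $\Om$ is bounded, then
$$J(t)=\int_\Om x\cdot u\,dx+3\int_\Om\Psi\,dx-\int_{\po}(x\cdot n)\Psi\,dS\le CN^{5/3}.$$

{\bf Case 2.} If $\Om=\R^3$, choose $z\in D_t$ in \eqref{J}, and put $R=1+\diam D_t\le CN$. Let $g$ be $(x-z)\cdot e$ multiplied by a cut-off that equals $1$ on $B_R(z)$ and is supported in $B_{2R}(z)$. We may assume $|g|\le2R$ and $|\D g|\le C$. Then
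$$J(t)=\int g\,u\cdot e\,dx+\int\Psi\,e\cdot\D g\,dx\le CR^{5/2}+CR^3N^{5/3}\le CN^{14/3}.$$

In both cases \eqref{mono} gives $Et\le CN^{1/\kappa}$.
\end{proof}

\section{Density of the Connection Condition}

Fix $\gamma\in(\alpha,1)$. We identify a field $m$ with a 1-form, so that $\curl m$ corresponds to $dm$, and $\curl m\cdot\D f$ is the coefficient of $dm\wedge df$. A smooth change of coordinates on a compact set multiplies this coefficient by a factor whose modulus is bounded above and away from zero.

Two elementary observations will be used repeatedly.
\begin{itemize}
\item[(a)] If a continuous function on a connected set takes its values in a union of $l$ intervals of length at most $\lambda$, then its oscillation is at most $l\lambda$.
\item[(b)] Consider functions on $\R^3$ whose supports have disjoint interiors and whose $C^{1,\gamma}$ norms are bounded by a common constant. If their sum converges in $C^1$, its $C^{1,\gamma}$ norm is bounded by a fixed multiple of that constant.
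\end{itemize}

The first step is to perturb a uniform field so that its lines merge.

\begin{lemma}\label{comb}
Let $Q=[0,1]^3$ and $\delta>0$. There are $H\in C^{1,\gamma}(\R^3)$, supported in $Q$, with $\|H\|_{C^{1,\alpha}}<\delta$, and a constant $C$, such that
$$\osc_Qf\le C\sup_Q\bigl|(\partial_2H,-\partial_1H,1)\cdot\D f\bigr|\qquad\forall f\in C^1(Q).$$
\end{lemma}

\begin{proof}
In polar coordinates $(\rho,\vartheta)$ on $\R^2$ let $h=\chi(\rho)\rho^{1+\gamma}\sin4\vartheta$. Here $\chi$ is smooth, equals $1$ for $\rho\le2/5$, and vanishes for $\rho\ge9/20$. Then $h\in C^{1,\gamma}$. On the diagonals, for $\rho\le2/5$, the field $(\partial_2h,-\partial_1h)$ points toward the origin and has length $4\rho^\gamma$. As $\gamma<1$, it carries the four points $(\pm\frac14,\pm\frac14)$ to the origin in a finite time $\tau_0$.

Put $\ell_j=\tau_02^{-j(1-\gamma)}$ and $s_j=\sum_{i\ge j}\ell_i$. Choose $\zeta\in C_c^\infty(0,1)$ with $\zeta\ge0$ and $\int\zeta=1$. For $x=(x',x_3)$ define
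$$H_j(x)=2^{-j(1+\gamma)}\,\zeta\Bigl(\frac{x_3-s_{j+1}}{\ell_j}\Bigr)\sum_ch\bigl(2^j(x'-c)\bigr),$$
where $c$ runs over the centers of the $4^j$ dyadic squares of side $2^{-j}$ in $[0,1]^2$. Let $H=\sum_{j\ge j_0}H_j$, with $j_0$ so large that $s_{j_0}\le1$.

Since $\ell_j\ge\tau_02^{-j}$, we have $H_j(x)=2^{-j(1+\gamma)}F_j(2^jx)$ with $F_j$ bounded in $C^{1,\gamma}$ uniformly in $j$. So the $H_j$ are bounded in $C^{1,\gamma}$, and $\|H_j\|_{C^{1,\alpha}}\le C2^{-j(\gamma-\alpha)}$. Their supports are disjoint. By (b), $H\in C^{1,\gamma}$, and $\|H\|_{C^{1,\alpha}}<\delta$ once $j_0$ is large.

Let $S$ be the supremum in the statement. Along any integral curve of $(\partial_2H,-\partial_1H,1)$ in $Q$, parametrized by $x_3$, the function $f$ is $S$-Lipschitz. Let $c$ be the center of a square of generation $j\ge j_0$, and $c'$ the center of one of its four children. In the variable $2^j(x'-c)$, the motion through the slab $s_{j+1}\le x_3\le s_j$ is that of $(\partial_2h,-\partial_1h)$, run for the time $2^{j(1-\gamma)}\ell_j=\tau_0$. Hence an integral curve joins $(c',s_{j+1})$ to $(c,s_j)$, and
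$$|f(c',s_{j+1})-f(c,s_j)|\le S\ell_j.$$

Every point $(x',0)\in Q$ is the limit of points $(c_j,s_j)$, where the $c_j$ are the centers of nested dyadic squares. By continuity, $|f(x',0)-f(c_{j_0},s_{j_0})|\le S$.

Finally, by Peano's theorem, every point of $Q$ is joined to the face $x_3=0$ by an integral curve in $Q$. (If the curve meets a lateral face, where the field is vertical, continue it vertically.) So every value of $f$ is within $2S$ of one of the $4^{j_0}$ numbers $f(c,s_{j_0})$. The result follows from (a).
\end{proof}

A \emph{box} for a 1-form $m$ is a set $B=h(Q)$, where $h$ is a smooth embedding of a neighborhood of $Q$ and $h^*dm=k\,dx_1\wedge dx_2$ on $Q$ for a constant $k\neq0$. The vortex lines in $B$ are the images of the vertical segments of $Q$. Push the form $kH\,dx_3$ forward by $h$. Lemma \ref{comb} then yields $\mu\in C^{1,\gamma}$, supported in $B$ and as small as we please in $C^{1,\alpha}$, such that
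\begin{equation}\label{box}
\osc_Bf\le C\sup_B|\curl(m+\mu)\cdot\D f|\qquad\forall f\in C^1(B).
\end{equation}
Note that $\mu$ and $\curl\mu$ vanish on $\partial B$.

\begin{proposition}\label{pdense}
Let $\bar m\in C_c^\infty(\Om,\R^3)$. There is a compact set $K\subset\Om$ with the following property. For every $\delta>0$, some $m_0\in C^{1,\gamma}$ supported in $K$ satisfies the Connection Condition and $\|m_0-\bar m\|_{C^{1,\alpha}}<\delta$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We choose $K$ and a field near its boundary. Since $\Om$ is diffeomorphic to $\R^3$, some smooth closed solid torus $K\subset\Om$ contains the support of $\bar m$ in its interior. Let $\theta\in\R/\mathbb Z$ be the coordinate along its circle factor, so that $d\theta$ is smooth near $K$. Near $\partial K$ use coordinates $(r,\theta,\sigma)$, where $\sigma\in\R/\mathbb Z$ is the meridian angle and $r$ is the depth below $\partial K$. Scale $r$ so that the collar $\{0\le r\le1\}$ misses the support of $\bar m$. Put
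$$\mathcal L=\{0\le r\le\tfrac12\},\qquad\mathcal C=\overline{K\setminus\mathcal L}.$$
Let $G$ vanish outside $K$, equal $r^{1+\gamma}/(1+\gamma)$ in the collar, and be smooth in the interior of $K$. Then $G\,d\theta\in C^{1,\gamma}$, and its exterior derivative in the collar is $r^\gamma dr\wedge d\theta$.

{\bf Step 2.} We treat the layer $\mathcal L$. In the space of the variables $(r,\theta,\sigma)$, the set $B_0=[\frac12,1]\times[0,1]^2$ is a box for $G\,d\theta$, with $x_1$ an affine function of $r^{1+\gamma}$. Fix a form $\mu$ for which \eqref{box} holds on $B_0$. For $j\ge1$ and $0\le i,l<2^j$, let
$$\Lambda_{jil}(r,\theta,\sigma)=(2^jr,\,2^j\theta-i,\,2^j\sigma-l),$$
$$B_{jil}=\Lambda_{jil}^{-1}(B_0),\qquad\mu_{jil}=2^{-j(2+\gamma)}\Lambda_{jil}^*\mu.$$
The sets $B_{jil}$ tile $\{0<r\le\frac12\}$. The components of $\mu_{jil}$ are $2^{-j(1+\gamma)}\mu\circ\Lambda_{jil}$. By (b), $\mu_{\mathcal L}=\sum\mu_{jil}$ belongs to $C^{1,\gamma}$, and it is supported in $\mathcal L$.

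On $B_{jil}$, the form $d(G\,d\theta+\mu_{\mathcal L})$ is $2^{-j(2+\gamma)}$ times the pull-back of $d(G\,d\theta+\mu)$. The Jacobian of $\Lambda_{jil}$ is $2^{3j}$. So \eqref{box} scales to
$$\osc_{B_{jil}}f\le C2^{-j(1-\gamma)}\sup_{\mathcal L}|\curl(G\,d\theta+\mu_{\mathcal L})\cdot\D f|.$$
Each box of generation $j\ge2$ touches one of generation $j-1$, and the four boxes of generation $1$ touch each other. We sum the geometric series and use the continuity of $f$ at $r=0$. For
$$m_1=\bar m+\varepsilon(G\,d\theta+\mu_{\mathcal L}),\qquad\varepsilon>0,$$
this gives
\begin{equation}\label{layer}
\osc_{\mathcal L}f\le C\varepsilon^{-1}\sup_{\mathcal L}|\curl m_1\cdot\D f|.
\end{equation}
Fix $\varepsilon$ so small that $\|m_1-\bar m\|_{C^{1,\alpha}}<\delta/3$.

{\bf Step 3.} We arrange that the vorticity has only hyperbolic zeros in $\mathcal C$. On $\mathcal C$ the field $\curl m_1$ is smooth, and it does not vanish on $\{\frac12\le r\le1\}$. Let $\chi$ be smooth, supported in the interior of $\mathcal C$, and equal to $1$ near the closure of the part of $K$ outside the collar. For $c\in\R^3$ set
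$$m_2=m_1+\tfrac12\chi\,c\times x,\qquad b=\curl m_2\ \text{ on }\mathcal C.$$
For small $c$ we have $\|m_2-m_1\|_{C^{1,\alpha}}<\delta/3$, and $b$ has no zeros in $\{\frac12\le r\le1\}$. Outside the collar $b=\curl m_1+c$. By Sard's theorem we may choose $c$ so that all zeros of $b$ are nondegenerate. They are then finite in number and interior to $\mathcal C$. Near $\partial\mathcal C$ the field $b$ is parallel to $\partial_\sigma$, so $\mathcal C$ is invariant under its flow.

At a zero $a_i$, the matrix $\D b$ is invertible and has trace zero. It has no eigenvalue on the imaginary axis, since a conjugate pair there would force the third eigenvalue to vanish. Hence there is a quadratic form $V$ in $a-a_i$ such that
$$b\cdot\D V\ge|a-a_i|^2$$
on a small open ball $Z_i$ about $a_i$. Take these balls with disjoint closures, contained in the interior of $\mathcal C$, and let $Z=\bigcup Z_i$.

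Consider the orbit of $a\in Z_i\setminus\{a_i\}$ while it stays in $Z_i$, and suppose $V(a)\ge0$. Since $b$ is Lipschitz, after unit time we have $V\ge c_1|a-a_i|^2$. From then on $V$ grows exponentially, because $|a-a_i|^2\ge c_2V$ at every point. If $V(a)<0$, reverse time and replace $V$ by $-V$. So the orbit reaches $\partial Z_i$, forward or backward, within the time
\begin{equation}\label{exit}
C\bigl(1+\bigl|\log|a-a_i|\bigr|\bigr).
\end{equation}

{\bf Step 4.} We find finitely many pairwise disjoint boxes in $\mathcal C$ that every orbit from $\mathcal C\setminus Z$ meets within a bounded time. The argument is that of Bowen and Walters (1972).

Each point of $\mathcal C\setminus Z$ has a relative neighborhood in $\mathcal C$ that is a box for $m_2$. At an interior point, take a surface transverse to $b$, with coordinates $x_1,x_2$ in which the flux form is $dx_1\wedge dx_2$, and let $x_3$ be the flow time. The flux form is invariant under the flow because $\diver b=0$. At a point of $\partial\mathcal C$, use the coordinates $(r^{1+\gamma},\theta,\sigma)$. Cover $\mathcal C\setminus Z$ by finitely many such boxes $h_1(Q),\dots,h_l(Q)$.

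Call $h_i(\Sigma\times\{s\})$ a \emph{section} if $\Sigma\subset[0,1]^2$ is a closed square and $0<s<1$. We construct pairwise disjoint sections, by induction on $i$, so that each vortex segment $h_i(\{x'\}\times[0,1])$ meets one of them.

Let $F$ be the union of the sections already chosen. By transversality and compactness, each segment of $h_i(Q)$ meets $F$ in a finite set. So each $x'\in[0,1]^2$ has a square relative neighborhood $\Sigma$ such that $h_i(\Sigma\times\{s\})$ misses $F$ for an open interval of heights $s$. Finitely many of these squares cover $[0,1]^2$. Assigning them distinct heights completes the induction.

Now thicken each section to $h_i(\Sigma\times[s,s+\eta])$. For small $\eta>0$ these sets are pairwise disjoint boxes $B_1,\dots,B_q\subset\mathcal C$. Let $\mathcal B$ be their union. Let $\tau(a)$ be the least time, forward or backward, in which the $b$-orbit of $a$ reaches $\mathcal B$. By construction $\tau$ is bounded on $\mathcal C\setminus Z$. By \eqref{exit}, it is bounded outside any neighborhood of the zeros of $b$, and it is dominated by an integrable function on $\mathcal C$.

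{\bf Step 5.} For each $B_j$ choose $\mu_j$ as in \eqref{box}, with $\sum_j\|\mu_j\|_{C^{1,\alpha}}<\delta/3$. Set
$$m_0=m_2+\sum_j\mu_j,\qquad\omega_0=\curl m_0.$$
Then $m_0\in C^{1,\gamma}$ is supported in $K$, and $\|m_0-\bar m\|_{C^{1,\alpha}}<\delta$.

Let $S=\sup_K|\omega_0\cdot\D f|$. On $\mathcal L$ we have $\omega_0=\curl m_1$, so $\osc_{\mathcal L}f\le CS$ by \eqref{layer}. On each $B_j$ we have $\osc f\le CS$ by \eqref{box}. On $\mathcal C\setminus\mathcal B$ we have $\omega_0=b$. Hence, if $a\in\mathcal C$ is not a zero of $b$, then $f(a)$ is within $\tau(a)S$ of a value of $f$ on $\mathcal B$.

Remove from $\mathcal C$ small open balls about the zeros that miss $\mathcal B$. The remaining set is connected, contains $\mathcal B$ and meets $\mathcal L$, and $\tau$ is bounded on it. By (a), the oscillation of $f$ on this set is at most $CS$. Therefore, for any $a_*\in\partial K$,
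$$|f-f(a_*)|\le CS\ \text{ on }\mathcal L,\qquad|f-f(a_*)|\le C(1+\tau)S\ \text{ a.e.\ on }\mathcal C.$$
These inequalities imply \eqref{CC}.
\end{proof}

We can now solve Problem A.

\begin{proposition}\label{pA}
Let $0<\alpha<1$, and let $\kappa$ be given by \eqref{kappa}.

(i) For a dense set of $u_0\in X^\alpha$, there is $c>0$ such that $1+\|\omega(t)\|_\infty\ge ct^\kappa$ for all $t\in[0,T)$.

(ii) For a dense $G_\delta$ set of $u_0\in X^\alpha$,
$$\limsup_{t\uparrow T}\frac{\|\omega(t)\|_\infty}{(1+t)^\beta}=\infty\qquad\forall\beta\in[0,\kappa).$$
\end{proposition}

\begin{proof}
A compactly supported $m_0\in C^{1,\gamma}$ is the limit in $C^{1,\alpha}$ of its mollifications, so $Pm_0\in X^\alpha$. Part (i) now follows from Propositions \ref{pgrow} and \ref{pdense} and the continuity of $P$.

For (ii), let $N\in\mathbb N$, let $\beta\in[0,\kappa)$ be rational, and put
\begin{equation}\label{F}
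\mathcal F_{N,\beta}=\{u_0\in X^\alpha:\ \|\omega(t)\|_\infty\le N(1+t)^\beta\ \ \forall t\in[0,T)\}.
\end{equation}
By Lemma \ref{std}(ii), every datum in this set has $T=\infty$.

The set is closed. Indeed, let $u_0^j\in\mathcal F_{N,\beta}$ converge to $u_0$, and let $t$ be less than the lifespan of $u_0$. Lemma \ref{std}(iv), with the solution from $u_0$ in the role of $\tilde u$, gives $u^j(t)\to u(t)$ in $L^2$. So $\omega^j(t)\to\omega(t)$ in distributions, and the bound passes to the limit.

Since $\beta<\kappa$, the set contains none of the data in (i), so it is nowhere dense. By Baire's theorem, the complement of the union of all the $\mathcal F_{N,\beta}$ is a dense $G_\delta$ set. On it the ratio in (ii) is unbounded, while it is bounded on each compact subinterval of $[0,T)$.
\end{proof}

\section{The Sobolev Growth Problem}

The Connection Condition is not available for smooth data (Section 6.2). We use instead the fact that Green's Identity forces every localized flow to deform the fluid. Let
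$$\nu=1\ \text{ for bounded }\Om,\qquad\nu=1/3\ \text{ for }\Om=\R^3.$$
Matrices are measured in the operator norm.

\begin{proposition}\label{pdef}
For every localized flow there is $c>0$ such that $\|\D A(t)\|_\infty\ge ct^\nu$ for all $t\in[0,T)$.
\end{proposition}

\begin{proof}
By \eqref{m}, $\|m\|_1\le\|m_0\|_1\|\D A\|_\infty$. For bounded $\Om$ this gives $|J(t)|\le C\|\D A\|_\infty$. In $\R^3$, take $z\in D_t$ in \eqref{J}. Since $\det\D y=1$,
$$\diam D_t\le C\|\D y\|_\infty\le C\|\D A\|_\infty^2,$$
so $|J(t)|\le C\|\D A\|_\infty^3$. The result follows from \eqref{mono} and $\|\D A\|_\infty\ge1$.
\end{proof}

Deformation amplifies short waves, as the next lemma shows.

\begin{lemma}\label{wkb}
Let $s\ge3$ be an integer, $u_0\in\mathcal S$, and $t_1,\delta,N>0$. Suppose that every datum in $\mathcal S$ within distance $\delta$ of $u_0$ in $H^s$ has lifespan greater than $t_1$, and that its solution has $H^s$ norm at most $N$ at time $t_1$. Then the flow with datum $u_0$ satisfies
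$$\delta\,\|\D A(t_1)\|_\infty^{s-1/2}\le\sqrt2\,N.$$
\end{lemma}

\begin{proof}
By Lemma \ref{std}(iii), $u$ is smooth on $[0,t_1]$. Write $L=\D u$, and let a dot denote $\partial_t+u\cdot\D$.

{\bf Step 1.} We choose a phase and an amplitude. Fix $a_0\in\Om$ and a unit vector $k_0$. Put $\psi=k_0\cdot A$ and $k=\D\psi$, so that $\dot\psi=0$ and $\dot k=-L^Tk$. Along particle paths consider
\begin{equation}\label{amp}
\dot q=-Lq+2\,\frac{k\cdot Lq}{|k|^2}\,k.
\end{equation}
This equation preserves $q\cdot k=0$. For two solutions orthogonal to $k$, the vector $q_1\times q_2$ is parallel to $k$, and so
$$\frac{d}{dt}\det(q_1,q_2,k)=-(\tr L)\det(q_1,q_2,k)=0.$$
Start from an orthonormal triple on the path of $a_0$, and put $\Lambda=|k(t_1,y(t_1,a_0))|$. Then $|q_1||q_2|\Lambda\ge1$ at time $t_1$. So some unit vector $q_0\perp k_0$ evolves into a vector of length at least $\Lambda^{-1/2}$.

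Let $q$ solve \eqref{amp} with $q(0,a)=\chi(a)q_0$, where $\chi\in C_c^\infty(\Om)$ and $\|\chi\|_2=1$.

{\bf Step 2.} We build an approximate solution. For large $\lambda$ let
$$v=\lambda^{-s-1}\curl\Bigl(\frac{q\times k}{|k|^2}\sin\lambda\psi\Bigr)=\lambda^{-s}q\cos\lambda\psi+\lambda^{-s-1}\curl\Bigl(\frac{q\times k}{|k|^2}\Bigr)\sin\lambda\psi.$$
This field is divergence free and compactly supported in $\Om$. By $\dot\psi=0$ and \eqref{amp},
$$\dot v+Lv=\D\Bigl(2\lambda^{-s-1}\frac{k\cdot Lq}{|k|^2}\sin\lambda\psi\Bigr)+O(\lambda^{-s-1}).$$
Also $(v\cdot\D)v=O(\lambda^{1-2s})=O(\lambda^{-s-1})$. Thus $u+\delta v$ solves \eqref{euler} with a force that is $O(\lambda^{-s-1})$ in $L^2$, and its gradient is bounded uniformly in $\lambda$.

Since $\|v(0)\|_{H^s}\to1/\sqrt2$, the hypothesis applies for large $\lambda$ to the exact solution $u^\lambda$ with datum $u_0+\delta v(0)\in\mathcal S$. By Lemma \ref{std}(iv), at time $t_1$,
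$$u^\lambda=u+\delta v+r^\lambda,\qquad\|r^\lambda\|_2=O(\lambda^{-s-1}).$$

{\bf Step 3.} At time $t_1$ let $G_\lambda=q\otimes k^{\otimes s}\cos^{(s)}(\lambda\psi)$, where $\cos^{(s)}$ is the $s$-th derivative of the cosine. Put $W=\bigl\||k|^sq\bigr\|_2$. Then $\D^sv=G_\lambda+O(\lambda^{-1})$.

The phase $\psi$ is linear in the coordinates $a$. So the Riemann--Lebesgue lemma gives
$$\|G_\lambda\|_2^2\to W^2/2,\qquad\int\D^su\cdot G_\lambda\to0.$$
After $s$ integrations by parts, $\int\D^sr^\lambda\cdot G_\lambda=O(\lambda^{-1})$. Hence $\int\D^su^\lambda\cdot G_\lambda\to\delta W^2/2$, and the Cauchy--Schwarz inequality yields $\delta W\le\sqrt2\,N$.

Now shrink the support of $\chi$ to $a_0$. By Step 1, $W$ tends to a limit that is at least $\Lambda^{s-1/2}$. The supremum of $\Lambda$ over $a_0$ and $k_0$ is $\|\D A(t_1)\|_\infty$.
\end{proof}

Problem B is solved by

\begin{proposition}\label{pB}
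Let $s\ge3$ be an integer. For a dense $G_\delta$ set of $u_0\in Y^s$,
$$\limsup_{t\uparrow T}\frac{\|u(t)\|_{H^s}}{(1+t)^\beta}=\infty\qquad\forall\beta\in\bigl[0,\nu(s-\tfrac12)\bigr).$$
\end{proposition}

\begin{proof}
Define $\mathcal F_{N,\beta}\subset Y^s$ as in \eqref{F}, with $\|u(t)\|_{H^s}$ in place of $\|\omega(t)\|_\infty$. Since $H^s\subset C^{1,1/2}$, its members have $T=\infty$. It is closed, by the argument used for \eqref{F} and the weak lower semicontinuity of the norm.

If it had an interior point, it would contain a closed ball of some radius $\delta$ about a nonzero $u_0\in\mathcal S$. Lemma \ref{wkb} and Proposition \ref{pdef} would then give
$$\delta\,(ct^\nu)^{s-1/2}\le\sqrt2\,N(1+t)^\beta\qquad\forall t>0.$$
This is impossible for $\beta<\nu(s-\frac12)$. Baire's theorem completes the proof.
\end{proof}

\section{Remarks and Examples}

\subsection{Implications}

The complement of $\mathcal F_{N,0}$ in \eqref{F} is open and dense, so it contains smooth data near every point of $X^\alpha$. Thus, given any $u_0\in X^\alpha$ and any $N$, there is a smooth datum arbitrarily close to $u_0$ in $L^2\cap C^{1,\alpha}$ whose vorticity exceeds $N$ at some time. In particular, every flow in this class with bounded vorticity, steady or not, is unstable in the maximum norm of the vorticity.

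Time reversal acts on the data by $u_0\mapsto-u_0$. Hence generic flows lose smoothness in both time directions.

If $y(t,\cdot)$ is the identity, then $m(t)=m_0$, and \eqref{mono} forces $Et=0$. So no localized flow ever returns all particles to their starting points. This is the counterpart for fluids of the uniqueness theorem of Knops and Stuart (1984).

\subsection{The Connection Condition and Regularity}

The restriction $\alpha<1$ is inherent in our solution of Problem A. Suppose that $\omega_0$ is Lipschitz and $K$ has smooth boundary. Let $\rho$ be a smooth defining function of $K$, positive inside. Then $|\omega_0|\le C\rho$ on $K$. For $f=\log(\varepsilon+\rho)$ near $K$, the right side of \eqref{CC} stays bounded as $\varepsilon\to0$, while the left side diverges. So the Connection Condition fails.

In Proposition \ref{pdense} the vortex lines branch, and they reach $\partial K$ in finite time. The particle paths remain unique, since the velocity is of class $C^{1,\gamma}$.

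\subsection{Omission of Hypotheses and Bounded Flows}

Gavrilov (2019) constructed nonzero smooth steady flows with compact support. After scaling and translation they fit in any $\Om$, and all their norms are constant in time. Hence ``generic'' cannot be replaced by ``nonzero'' in Propositions \ref{pA} and \ref{pB}, and the Connection Condition cannot be dropped from Proposition \ref{pgrow}.

Proposition \ref{pdef} needs the hypothesis at the wall. A rigid rotation of a ball about its center solves \eqref{euler} and has $\|\D A\|_\infty=1$ for all time. Its vorticity does not vanish near $\po$.

Our results do not decide whether the generic lifespan is finite or infinite. They do not show that the vorticity itself is generically unbounded in the topology of $H^s$ or $C^\infty$; in $H^s$ we obtain growth of the top norm only. The torus, containers that are not star-shaped, and data with vorticity on the wall are not covered. We do not expect the exponents in \eqref{kappa} to be optimal.

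\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Alazard, T., Said, A.R. (2026). Generic small-scale creation in the two-dimensional Euler equation. Preprint.

Alberti, G., Crippa, G., Mazzucato, A.L. (2019). Exponential self-similar mixing by incompressible flows. J. Amer. Math. Soc. 32, 445--490.

Bahouri, H., Chemin, J.-Y., Danchin, R. (2011). Fourier Analysis and Nonlinear Partial Differential Equations. Springer.

Beale, J.T., Kato, T., Majda, A. (1984). Remarks on the breakdown of smooth solutions for the 3-D Euler equations. Comm. Math. Phys. 94, 61--66.

Bourguignon, J.P., Brezis, H. (1974). Remarks on the Euler equation. J. Funct. Anal. 15, 341--363.

Bowen, R., Walters, P. (1972). Expansive one-parameter flows. J. Differential Equations 12, 180--193.

Chen, J., Hou, T.Y. (2022). Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I: Analysis. Preprint.

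Choi, K., Jeong, I.-J. (2021). On vortex stretching for anti-parallel axisymmetric flows. Preprint.

de Bouard, A., Saut, J.-C. (1997). Solitary waves of generalized Kadomtsev--Petviashvili equations. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 14, 211--236.

Drivas, T.D., Elgindi, T.M. (2023). Singularity formation in the incompressible Euler equation in finite and infinite time. EMS Surv. Math. Sci. 10, 1--100.

Drivas, T.D., Elgindi, T.M., Jeong, I.-J. (2024). Twisting in Hamiltonian flows and perfect fluids. Invent. Math. 238, 331--370.

Dutrifoy, A. (2003). Precise regularity results for the Euler equations. J. Math. Anal. Appl. 282, 177--200.

Elgindi, T.M. (2021). Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$. Ann. of Math. 194, 647--727.

Ferrari, A.B. (1993). On the blow-up of solutions of the 3-D Euler equations in a bounded domain. Comm. Math. Phys. 155, 277--294.

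Friedlander, S., Vishik, M.M. (1991). Instability criteria for the flow of an inviscid incompressible fluid. Phys. Rev. Lett. 66, 2204--2206.

Gavrilov, A.V. (2019). A steady Euler flow with compact support. Geom. Funct. Anal. 29, 190--197.

Gustafson, S., Miller, E., Tsai, T.-P. (2023). Growth rates for anti-parallel vortex tube Euler flows in three and higher dimensions. Preprint.

Knops, R.J., Stuart, C.A. (1984). Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity. Arch. Rational Mech. Anal. 86, 233--249.

Koch, H. (2002). Transport and instability for perfect fluids. Math. Ann. 323, 491--523.

Kumar, A. (2024). Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields. Arch. Rational Mech. Anal. 248.

Kuz'min, G.A. (1983). Ideal incompressible hydrodynamics in terms of the vortex momentum density. Phys. Lett. A 96, 88--90.

Lifschitz, A., Hameiri, E. (1991). Local stability conditions in fluid dynamics. Phys. Fluids A 3, 2644--2651.

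Lokharu, E., Nilsson, D. (2026). Nonexistence of fully localized three-dimensional solitary gravity waves. arXiv:2612.05401.

Morgulis, A., Shnirelman, A., Yudovich, V. (2008). Loss of smoothness and inherent instability of 2D inviscid fluid flows. Comm. Partial Differential Equations 33, 943--968.

Oseledets, V.I. (1989). On a new way of writing the Navier--Stokes equation. The Hamiltonian formalism. Russian Math. Surveys 44, 210--211.

Rosakis, P. (2025). Uniqueness for some mixed problems of nonlinear elastostatics. arXiv:2504.09600.

Vasseur, A.F., Vishik, M. (2020). Blow-up solutions to 3D Euler are hydrodynamically unstable. Comm. Math. Phys. 378, 557--568.

Yudovich, V.I. (1974). On the loss of smoothness of the solutions of the Euler equations (in Russian). Dinamika Sploshn. Sredy 16, 71--78.

Yudovich, V.I. (2000). On the loss of smoothness of the solutions of the Euler equations and the inherent instability of flows of an ideal fluid. Chaos 10, 705--719.

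\endgroup
\end{document}
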